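\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Energy conservation without CFL condition]{Long-time energy conservation of splitting methods for nonlinear Schr\"odinger equations without CFL condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study time-splitting methods with step size $\tau$ for the nonlinear Schr\"odinger equation on $\R^d$, $d=2,3$, for a class of smooth nonlinearities and potentials that admits stable solitons. We first prove a regularity estimate for the numerical solution, in which every Sobolev norm grows at most like $t^{1/2}$, up to logarithmic factors. We then show that any splitting method of order $r$ with real coefficients conserves the energy up to $\tau^{r-\vep}$ for $t\le\tau^{-M}$. Here $M$ and $\vep>0$ are arbitrary and the initial datum is sufficiently smooth. The result needs (i) no CFL condition or frequency filter, (ii) no non-resonance condition on $\tau$, and (iii) no smallness or scattering of the solution. It implies that ground states are orbitally stable under the numerical flow on the same time scale. The proof combines the discrete Duhamel formula with a phase cancellation that is unaffected by numerical resonances. It also gives subpolynomial growth of the Sobolev norms of smooth exact solutions. On the torus, by contrast, the energy can reach size $\tau^{-1}$ in time $O(|\ln\tau|)$.
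\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the nonlinear Schr\"odinger equation in dimension $d\in\{2,3\}$,
\begin{equation}\label{eq:nls}
\left\{
\begin{aligned}
&i\partial_tu=-\Delta u+V(x)u+f(|u|^2)u, && t\ge0,\quad x\in\R^d,\\
&u(0,x)=u_0(x), && x\in\R^d,
\end{aligned}
\right.
\end{equation}
where $V$ and $f$ are smooth and real-valued. The flow conserves the $L^2$-norm and the energy
\begin{equation}\label{eq:energy}
E(u):=\int_{\R^d}\big(|\nabla u|^2+V|u|^2+G(|u|^2)\big)\rmd x,\qquad G(\rho):=\int_0^\rho f .
\end{equation}
Our examples are the saturable nonlinearity $f(\rho)=-\rho/(1+\rho)$, the cubic-quintic nonlinearity $f(\rho)=-\rho+\rho^2$ in two dimensions, and the Gross--Pitaevskii equation $f(\rho)=\rho$ with a potential well. These models have bound states, so their solutions need not disperse.

The most common integrators for \eqref{eq:nls} alternate the two explicit flows
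\[
S_tu:=e^{it\Delta}u,\qquad K_tu:=e^{-it(V+f(|u|^2))}u .
\]
Given a step size $\tau>0$ and real coefficients $a_j,b_j$, the approximation $u^n$ of $u(n\tau)$ is
\begin{equation}\label{eq:scheme}
u^{n+1}=\Phi_\tau u^n,\quad u^0=u_0,\qquad \Phi_\tau:=S_{a_{q-1}\tau}K_{b_{q-1}\tau}\cdots S_{a_0\tau}K_{b_0\tau}.
\end{equation}
The method has order $r\ge1$ if, as formal series in two non-commuting variables $X$ and $Y$,
\begin{equation}\label{eq:order}
e^{\tau b_0Y}e^{\tau a_0X}\cdots e^{\tau b_{q-1}Y}e^{\tau a_{q-1}X}=e^{\tau(X+Y)}+O(\tau^{r+1}).
\end{equation}
The Lie--Trotter method $S_\tau K_\tau$ has order one, and the Strang method $K_{\tau/2}S_\tau K_{\tau/2}$ has order two. Convergence on bounded time intervals is classical \cite{BBD,Lub}. The error constants grow exponentially in time, so these results stop at $t\sim|\ln\tau|$.

For Hamiltonian ordinary differential equations, backward error analysis shows that such methods nearly conserve the energy over times longer than any power of $\tau^{-1}$ \cite{BG,HLW}. Extending this to partial differential equations is a central problem of geometric numerical integration \cite{Faou}. The obstacle is that $S_\tau$ cannot distinguish values of $|\xi|^2$ that differ by an element of $2\pi\Z/\tau$. On a periodic domain these \emph{numerical resonances} cause true instabilities, around plane waves \cite{WH} and around solitons \cite{Lak}.

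Existing results get around the resonances in one of three ways.
\begin{enumerate}[(a)]
\item \emph{A CFL condition.} Faou and Gr\'ebert \cite{FG} construct modified energies when the frequencies are cut off at $\tau|\xi|^2\le c$, or when $S_\tau$ is replaced by an implicit approximation; see \cite{DF} for the linear case. Under a CFL condition, Bambusi, Faou and Gr\'ebert \cite{BFG} prove long-time stability of the one-dimensional cubic soliton.
\item \emph{Small data and non-resonant step sizes.} This is the setting of modulated Fourier expansions and Birkhoff normal forms on the torus \cite{GL,FGP}.
\item \emph{Scattering.} Carles and Su \cite{CS} obtain uniform-in-time error bounds for a filtered Lie--Trotter method applied to defocusing equations whose solutions scatter. Bal \cite{Bal} recently studied uniform-in-time convergence for the linear equation through scattering theory.
\end{enumerate}
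None of these covers the unmodified scheme \eqref{eq:scheme} applied to a large solution that does not disperse. To our knowledge, it has remained open whether the energy is then conserved over times $\tau^{-M}$ for every $M$. Theorem \ref{thm:main} answers this affirmatively on $\R^2$ and $\R^3$.

Our question is motivated by an idea of Bal and Wang \cite{BW}. They analyze an exponential integrator for a linear equation with a concentrated potential, without any restriction on the step size. They work directly with the discrete Duhamel expansion and do not exclude the resonant set. Instead they show by the co-area formula that its contribution is small, because the frequency variable is continuous and the phase crosses each resonant level transversally. We show by dispersive and propagation estimates that resonances are likewise harmless for the long-time regularity of a nonlinear scheme. The difficulty is that the potential is now the numerical solution itself, which is large, moves, and is controlled only through its mass and energy.

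Section \ref{sec:main} states the results and explains the proof. Section \ref{sec:reg} contains the regularity estimates, and Section \ref{sec:energy} the energy estimates. Section \ref{sec:torus} compares with the periodic problem, and Section \ref{sec:concl} concludes.

\subsection*{Notation}
We write $\|\cdot\|$ for the norm of $L^2(\R^d)$ and for the operator norm on it, and $\|\cdot\|_p$ for the $L^p$-norm. The Fourier transform is unitary, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\nabla^su$ is the family of all derivatives of order $s$. Fix a smooth function $0\le\pi\le1$ with $\pi(\xi)=0$ for $|\xi|\le1$ and $\pi(\xi)=1$ for $|\xi|\ge2$. Let $\Pi_N$ be the Fourier multiplier with symbol $\pi(\xi/N)$. We use the local maximal function and the norm
\[
\cM z(x):=\sup_{0<R\le1}\frac1{|B(x,R)|}\int_{B(x,R)}|z|,\qquad
\|z\|_*:=\sup\{\|wz\|:\ \|w\|\le1,\ \|w\|_\infty\le1\}.
\]
They have the following properties:
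\begin{enumerate}[(i)]
\item $\|z\|_*\le\min\{\|z\|,\|z\|_\infty\}$ and $\|wz\|\le(\|w\|+\|w\|_\infty)\|z\|_*$;
\item $\|\cM z\|\le C\|z\|$ and $\|\cM z\|_\infty\le\|z\|_\infty$;
\item $\|\cM z\|_*\le C\|z\|_*$.
\end{enumerate}
For (iii), note that the set $\{|z|>\|z\|_*\}$ has measure at most one. The part of $z$ on this set has $L^2$-norm at most $\|z\|_*$, and (i) and (ii) apply to the two parts of $z$.

Constants $C$ may depend on $d$, $V$, $f$, the coefficients of the method, and the fixed parameters of the statement being proved. They never depend on $\tau$, on the number of steps, or on the parameters $\Lambda$ and $N$ below.

\section{Main results and ideas of the proof}\label{sec:main}

We assume throughout that
\begin{equation}\label{eq:A1}
V\in\mathcal S(\R^d),\qquad f\in C^\infty([0,\infty)),\qquad f(0)=0,\qquad\text{each $f^{(k)}$ is polynomially bounded},
\end{equation}
and that
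\begin{equation}\label{eq:A2}
|f'(\rho)|\le C(1+\rho)^{1/2}\quad\text{if }d=3 .
\end{equation}
To bound the $H^1$-norm by the energy, we also use
\begin{equation}\label{eq:A3}
G(\rho)\ge-C(\rho+\rho^{1+\sigma})\quad\text{for some }0<\sigma<2/d .
\end{equation}
The examples of the introduction satisfy all three assumptions. By the Gagliardo--Nirenberg inequality, \eqref{eq:A3} gives
\begin{equation}\label{eq:coercive}
\|u\|_{H^1}^2\le2E(u)+C(\|u\|).
\end{equation}

\subsection{Main results}
Extend $a_j$ and $b_j$ periodically in $j$, and define the stages of the method by
\begin{equation}\label{eq:stages}
v_0:=u_0,\qquad v_{j+1}:=S_{a_j\tau}K_{b_j\tau}v_j .
\end{equation}
Then $u^n=v_{nq}$ and $\|v_j\|=\|u_0\|$. For an integer $s\ge2$, all stages belong to $H^s$ if $u_0$ does. We begin with the regularity of the numerical solution.

\begin{theorem}\label{thm:reg}
Assume \eqref{eq:A1} and \eqref{eq:A2}. Let $s\ge2$ be an integer and $M,A\ge1$. There exist $\gamma,C,\Lambda_0>0$ with the following property. Suppose that $\|u_0\|_{H^s}\le A$, $\Lambda\ge\Lambda_0$, $0<\tau\le\Lambda^{-4}$, $J\tau\le\Lambda^M$, and
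\begin{equation}\label{eq:apriori}
\|v_j\|_{H^1}\le A,\qquad\|v_j\|_{H^2}\le\Lambda,\qquad0\le j\le J .
\end{equation}
Then
\[
\|v_j\|_{H^s}\le C(\ln\Lambda)^\gamma(1+J\tau)^{1/2},\qquad0\le j\le J .
\]
\end{theorem}

The power of time does not depend on $s$. The estimate is also uniform as $\tau\to0$, so it passes to the exact solution.

\begin{corollary}\label{cor:exact}
Assume \eqref{eq:A1}--\eqref{eq:A3}, and let $u_0\in H^s$ for an integer $s\ge4$. The solution of \eqref{eq:nls} satisfies
\[
\|u(t)\|_{H^s}\le C(1+t)^{1/2}\ln^\gamma(2+t),\qquad t\ge0 .
\]
If $u_0\in\bigcap_sH^s$, then $\|u(t)\|_{H^k}\le C_{k,\vep}(1+t)^\vep$ for all $k$ and all $\vep>0$.
\end{corollary}

For comparison, the exponents in the classical polynomial bounds \cite{Bou,Sta,CDKS} grow linearly in $s$. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:A1}--\eqref{eq:A3}, and let the method have order $r$. For all $M\ge1$, $0<\vep\le1/4$ and $k\in\mathbb N$, there is an integer $s$ with the following property. For every $A_0>0$ there exist $\tau_0,C>0$ such that, if $\|u_0\|_{H^s}\le A_0$ and $0<\tau\le\tau_0$, then
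\[
|E(u^n)-E(u_0)|\le\tau^{r-\vep},\qquad\|u^n\|_{H^1}\le C,\qquad\|u^n\|_{H^k}\le\tau^{-\vep},\qquad0\le n\tau\le\tau^{-M}.
\]
\end{theorem}

Every small step size is allowed, and the scheme acts on all frequencies $\xi\in\R^d$.

Next, let $\mathcal G_\mu$ be the set of minimizers of $E$ under the constraint $\|u\|^2=\mu$, and let $E_\mu$ be the minimum. We call $\mathcal G_\mu$ \emph{variationally stable} if it is nonempty and $\operatorname{dist}_{H^1}(w_n,\mathcal G_\mu)\to0$ whenever $\|w_n\|^2\to\mu$ and $E(w_n)\to E_\mu$. This is the property behind the Cazenave--Lions stability theorem \cite{CL}. See \cite{CSp} for the two-dimensional cubic-quintic equation.

\begin{corollary}\label{cor:soliton}
Assume \eqref{eq:A1}--\eqref{eq:A3}, and let $\mathcal G_\mu$ be variationally stable. For every $M\ge1$ there is $s$, and for every $\eta>0$ there is $\delta>0$, such that the following holds. If $u_0\in H^s$, $\operatorname{dist}_{H^1}(u_0,\mathcal G_\mu)\le\delta$, and $\tau$ is small enough in terms of $M$, $\eta$ and $\|u_0\|_{H^s}$, then
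\[
\operatorname{dist}_{H^1}(u^n,\mathcal G_\mu)\le\eta,\qquad0\le n\tau\le\tau^{-M}.
\]
\end{corollary}

\begin{remark}\label{rem:1d}
The proof does not cover $d=1$. The dispersive decay is then $|t|^{-1/2}$, and the logarithm in Lemma \ref{lem:disp} becomes a power of the final time.
\end{remark}

\subsection{Ideas and difficulties of the proofs of Theorems \ref{thm:reg} and \ref{thm:main}}
For every $Q$, formal backward error analysis gives a modified energy that changes by at most $C\tau^Q(1+\|u^n\|_{H^m})^m$ per step, where $m$ depends on $Q$. The task is therefore to keep $\|u^n\|_{H^m}$ below an arbitrarily small power of $\tau^{-1}$ up to time $\tau^{-M}$. Theorem \ref{thm:reg} with $s\gg m$ does this by interpolation.

To prove Theorem \ref{thm:reg}, we write $K_{b_j\tau}v_j=v_j-i\tau F_j$, where
\begin{equation}\label{eq:F}
F_j:=\Big(\int_0^{b_j}e^{-i\theta\tau g_j}\,\rmd\theta\Big)g_jv_j,\qquad g_j:=V+f(|v_j|^2).
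\end{equation}
With $t_j:=\tau(a_0+\dots+a_{j-1})$, the stages satisfy the discrete Duhamel formula
\begin{equation}\label{eq:duhamel}
v_j=S_{t_j}u_0-i\tau\sum_{k<j}S_{t_j-t_k}F_k .
\end{equation}
Let $z_j$ be the high-frequency part of $\nabla^sv_j$. Its equation contains terms such as $v_k^2\,\overline{z_k}$, which couple $\xi$ with approximately $-\xi$. For the Lie--Trotter method the associated phase is $e^{2ik\tau|\xi|^2}$. Its sum over $k$ has no cancellation on the spheres $|\xi|^2\in\pi\Z/\tau$, so a normal form cannot remove these terms.

As in \cite{BW}, we keep the resonant frequencies and estimate them. The quantity to control is
\begin{equation}\label{eq:key}
\tau\sum_j\|W_jS_{t_j}\Pi_N\phi\|^2,\qquad W_j\approx|v_j| .
\end{equation}
Suppose first that $W_j$ does not depend on $j$ and that $t_j=j\tau$. Parseval's identity in $j$ then expresses \eqref{eq:key} through sums over the spheres $|\xi|^2\in(\theta+2\pi\Z)/\tau$, which resembles the situation met in \cite{BW}. When the weight moves by $y$ in time $t$, the phase becomes $y\cdot\xi-t|\xi|^2$. Its gradient is still large on $|\xi|\ge N$, provided that $|y|\le N|t|$. We use this transversality by integrating by parts in $\xi$. This treats all resonant spheres at once.

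It remains to show that the weight does move slowly. Because $K_t$ preserves the modulus, $|v_j|^2$ is transported by the free flow alone. Hence it is, after normalization, the law of a random path with bounded mean speed. At each time, all but a mass $O(N^{-1}\ln\Lambda)$ lies on paths that are slow on every relevant time scale. The remainder is handled by the dispersive estimate, at the cost of a logarithm when $d\ge2$. Thus \eqref{eq:key} gains a power of $N$ and loses only logarithms, and the Duhamel sum can be absorbed with $N$ equal to a power of $\ln\Lambda$.

Several ingredients have well-known relatives. The integration by parts is a propagation estimate of Enss type \cite{Enss}. Regularity of the non-dispersive part of a solution appears in Tao \cite{Tao}, and long-time space-time bounds for high frequencies in Dodson \cite{Dod}. See also Soffer \cite{Sof} for time-dependent potentials. Our treatment of the restriction $k<j$ in \eqref{eq:duhamel} is the Rademacher--Menshov decomposition, as in \cite{CK}.

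\section{Regularity estimates for the numerical solution}\label{sec:reg}

Until the end of the proof of Theorem \ref{thm:reg}, its hypotheses are in force and $\Lambda_0$ is large. We set $\ell:=\ln\Lambda$. The indices $j$ and $k$ range over $\{0,\dots,J\}$. We may assume that $u_0\ne0$.

\subsection{Some auxiliary results}
By \eqref{eq:order} we have $a_0+\dots+a_{q-1}=1$, so $|t_j-j\tau/q|\le C\tau$. Consequently $|t_j-t_k|\le C\Lambda^M$, and
\begin{equation}\label{eq:count}
\tau\,\#\{k:|t_j-t_k|\le h\}\le Ch,\qquad h\ge\tau .
\end{equation}
For $1\le N\le\Lambda$ we put $L:=\lceil(N\tau)^{-1}\rceil$. Since $L\ge\Lambda^3$,
\begin{equation}\label{eq:L}
L\tau\le\frac2N,\qquad|t_j-t_k|\ge\frac{\tau|j-k|}{2q}\quad\text{for }|j-k|\ge L .
\end{equation}
For bounded operators $T_j$ on $L^2$, the $TT^*$ argument and Schur's test give
\begin{equation}\label{eq:schur}
\tau\sum_j\|T_j\phi\|^2\le\Big(\max_j\ \tau\sum_k\|T_jT_k^*\|\Big)\|\phi\|^2 .
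\end{equation}

The first estimate allows weights with arbitrary time dependence.

\begin{lemma}\label{lem:disp}
Let $\tau\le\eta\le1$, and suppose that $\|w_j\|_\infty\le1$ and $\|w_j\|\le\eta$ for all $j$. Then
\[
\tau\sum_j\|w_jS_{t_j}\phi\|^2\le C\ell\eta\|\phi\|^2 .
\]
In particular, $\tau\sum_j\|S_{t_j}\phi\|_*^2\le C\ell\|\phi\|^2$.
\end{lemma}

\begin{proof}
Take $T_j=w_jS_{t_j}$. Since $\|S_t\|_{L^1\to L^\infty}\le|t|^{-d/2}$, we have $\|T_jT_k^*\|\le\min\{1,\eta^2|t_j-t_k|^{-d/2}\}$. Group the indices $k$ dyadically according to $|t_j-t_k|/\eta$. By \eqref{eq:count},
\[
\tau\sum_k\|T_jT_k^*\|\le C\eta+C\eta^2\sum_{i\ge0,\ 2^i\eta\le C\Lambda^M}(2^i\eta)^{1-d/2}.
\]
The last term is at most $C\eta^{3/2}$ if $d=3$, and at most $C\eta^2(\ell+|\ln\eta|)$ if $d=2$. Now apply \eqref{eq:schur}. For the second claim, take $\eta=1$ and the supremum over each $w_j$.
\end{proof}

The second estimate is the phase cancellation. It holds for all frequencies above $N$, resonant or not.

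\begin{lemma}\label{lem:phase}
Let $1\le N\le\Lambda$ and $I\subset\{0,\dots,J\}$. Suppose that the points $y_j\in\R^d$, $j\in I$, satisfy
\begin{equation}\label{eq:slow}
|y_j-y_k|\le\frac{N\tau|j-k|}{2q}\qquad\text{for }j,k\in I,\ |j-k|\ge L .
\end{equation}
Then
\[
\tau\sum_{j\in I}\|1_{B(y_j,2)}S_{t_j}\Pi_N\phi\|^2\le CN^{-1}\|\phi\|^2 .
\]
\end{lemma}

\begin{proof}
Take $T_j=1_{B(y_j,2)}S_{t_j}\Pi_N$. Fix $j,k\in I$ with $|j-k|\ge L$, and put $t=t_j-t_k$ and $y=y_j-y_k$. Then $|y|\le N|t|$ by \eqref{eq:L}. The norm $\|T_jT_k^*\|$ is the supremum, over unit vectors $g,h\in L^2$ supported in $B(0,2)$, of
\begin{equation}\label{eq:osc}
\Big|\int_{\R^d}e^{i\Psi(\xi)}\,\pi(\xi/N)^2\,\widehat g(\xi)\overline{\widehat h(\xi)}\,\rmd\xi\Big|,\qquad\Psi(\xi):=y\cdot\xi-t|\xi|^2 .
\end{equation}
On $|\xi|\ge N$ we have $|\nabla\Psi|=|y-2t\xi|\ge N|t|$. The vector field $\beta:=-i\nabla\Psi/|\nabla\Psi|^2$ satisfies $\beta\cdot\nabla e^{i\Psi}=e^{i\Psi}$ there, and
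\[
|\partial^\alpha\beta|\le C|t|^{|\alpha|}|\nabla\Psi|^{-1-|\alpha|}\le C(N|t|)^{-1},\qquad|\alpha|\le2 .
\]
The support condition bounds $\widehat g$ and $\widehat h$ in $H^2$, so the amplitude in \eqref{eq:osc} is bounded in $W^{2,1}$. Two integrations by parts give
\[
\|T_jT_k^*\|\le C(N|t|)^{-2}\le C(N\tau|j-k|)^{-2}.
\]
For $|j-k|<L$ we use $\|T_jT_k^*\|\le1$. Hence
\[
\tau\sum_{k\in I}\|T_jT_k^*\|\le2L\tau+C\tau\sum_{i\ge L}(N\tau i)^{-2}\le CN^{-1},
\]
and \eqref{eq:schur} applies.
\end{proof}

We also need a uniform bound. In two dimensions it is a weak form of the Brezis--Gallouet inequality \cite{BrG}.

\begin{lemma}\label{lem:sup}
We have $\|v_j\|_\infty\le C\ell$ for all $j$.
\end{lemma}

\begin{proof}
Let $P_\lambda$, $\lambda=2,4,8,\dots$, be smooth Littlewood--Paley projections. By Bernstein's inequality, the frequencies below $2$ contribute at most $C$. The dyadic frequencies above $\Lambda^2$ contribute at most
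\[
C\sum_{\lambda>\Lambda^2}\lambda^{d/2-2}\|v_j\|_{H^2}\le C .
\]
It therefore suffices to prove that $\|P_\lambda v_j\|_\infty\le C$ for $\lambda\le\Lambda^2$. If $d=2$, this follows from Bernstein's inequality and the $H^1$ bound.

Let $d=3$. From $i\tau F_k=(1-e^{-ib_k\tau g_k})v_k$ and \eqref{eq:A2},
\[
|\nabla F_k|\le|b_k|\big(|g_k||\nabla v_k|+|\nabla g_k||v_k|\big)\le C\big(|V|+|v_k|^2+|v_k|^3\big)|\nabla v_k|+C|\nabla V||v_k| .
\]
Since $H^1\subset L^4\cap L^6$, we get $\|\nabla F_k\|_1\le C$, and thus $\|P_\lambda F_k\|_1\le C\lambda^{-1}$. We use \eqref{eq:duhamel}, the dispersive estimate, and \eqref{eq:count} with $h=2^i\lambda^{-2}\ge\tau$, $i\ge0$. This gives
\[
\|P_\lambda v_j\|_\infty\le C\|u_0\|_{H^2}+C\lambda^{-1}\tau\sum_k\min\{\lambda^3,|t_j-t_k|^{-3/2}\}\le C .\qedhere
\]
\end{proof}

Define
\begin{equation}\label{eq:WZ}
W_j:=\cM v_j+\langle x\rangle^{-d},\qquad Z_j:=\cM v_j+\cM(\nabla^sv_j).
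\end{equation}
Lemma \ref{lem:sup} gives
\begin{equation}\label{eq:Wbound}
\|W_j\|+\|W_j\|_\infty\le C\ell .
\end{equation}
The following pointwise Moser estimate is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:moser}
There is $p\ge0$, depending only on $s$ and $f$, such that $|\nabla^sF_j|\le C\ell^pW_j^2Z_j$ almost everywhere.
\end{lemma}

\subsection{Interaction of high frequencies with the numerical solution}
Let $\mu:=\|u_0\|^2$. We first describe the motion of the mass.

\begin{lemma}\label{lem:paths}
There are random points $X_0,\dots,X_J$ in $\R^d$, defined on one probability space, such that $X_j$ has density $|v_j|^2/\mu$ and
\[
\mu\,\mathbb E|X_{j+1}-X_j|\le C\tau,\qquad0\le j<J .
\]
\end{lemma}

\begin{proof}
Let $w:=K_{b_j\tau}v_j$. Then $|w|=|v_j|$ and $v_{j+1}=S_{a_j\tau}w$, so $\|w\|_{H^1}\le A$. For a bounded $1$-Lipschitz function $h$,
\[
\Big|\frac{\rmd}{\rmd t}\int h|S_tw|^2\Big|=2\Big|\operatorname{Im}\int\overline{S_tw}\,\nabla S_tw\cdot\nabla h\Big|\le2A^2 .
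\]
Hence $\int h\,(|v_{j+1}|^2-|v_j|^2)\le C\tau$.

We use the Kantorovich--Rubinstein theorem \cite[Theorems 1.3 and 1.14]{Vil}. It states that any two Borel probability measures $\nu,\nu'$ on $\R^d$ have a coupling $(X,X')$ with $\mathbb E|X-X'|=\sup_h\int h\,\rmd(\nu-\nu')$, the supremum being over bounded $1$-Lipschitz functions. This gives a suitable coupling of each pair of consecutive densities. Take $(X_j)$ to be the Markov chain whose transition kernels are the conditional laws of these couplings.
\end{proof}

We can now estimate \eqref{eq:key}.

\begin{proposition}\label{prop:key}
For $1\le N\le\Lambda$,
\[
\tau\sum_j\|W_jS_{t_j}\Pi_N\phi\|^2\le C\ell^3N^{-1/4}\|\phi\|^2 .
\]
\end{proposition}

\begin{proof}
Assume that $\|\phi\|=1$, and write $\phi_j:=S_{t_j}\Pi_N\phi$.

\emph{Step 1: the averaged density.} Put
\[
\rho_j(x):=\int_{B(x,2)}|v_j|^2=\mu\,\mathbb P(|X_j-x|<2).
\]
We claim that
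\begin{equation}\label{eq:rho}
\tau\sum_j\int\rho_j|\phi_j|^2\le C\ell^2N^{-1}.
\end{equation}
Call the index $j$ \emph{slow} for a given path if
\begin{equation}\label{eq:good}
\sum_{0\le k<J,\ |k-j|\le2^iL}|X_{k+1}-X_k|\le\frac{N\tau\,2^iL}{4q}\qquad\text{for all integers }i\ge0,
\end{equation}
and \emph{fast} otherwise. By Lemma \ref{lem:paths} and Markov's inequality, \eqref{eq:good} fails for a given $i$ with probability at most $C/(\mu N)$. The left-hand side no longer changes once $2^iL\ge J$, and $J/L\le\Lambda^{M+1}$. So only $C\ell$ values of $i$ need to be checked, and
\begin{equation}\label{eq:fast}
\mu\,\mathbb P(j\text{ is fast})\le C\ell N^{-1}.
\end{equation}
Split $\rho_j=\rho_j^{\rm slow}+\rho_j^{\rm fast}$ according to these two events.

If $j$ is slow and $|j-k|\ge L$, choose $i$ with $|j-k|\le2^iL\le2|j-k|$. Then \eqref{eq:good} gives $|X_j-X_k|\le N\tau|j-k|/(2q)$. Thus, for each path, Lemma \ref{lem:phase} applies to its set of slow indices, and
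\[
\tau\sum_j\int\rho_j^{\rm slow}|\phi_j|^2=\mu\,\mathbb E\Big[\tau\sum_{j\text{ slow}}\|1_{B(X_j,2)}\phi_j\|^2\Big]\le CN^{-1}.
\]
By \eqref{eq:fast}, $\|\rho_j^{\rm fast}\|_1+\|\rho_j^{\rm fast}\|_\infty\le C\ell N^{-1}$. Apply Lemma \ref{lem:disp} with $\eta=1$ to the weights $(\rho_j^{\rm fast})^{1/2}$, divided by $(C\ell N^{-1})^{1/2}$. This bounds the fast part by $C\ell^2N^{-1}$ and proves \eqref{eq:rho}.

\emph{Step 2: the maximal function.} Let $\delta:=N^{-1/4}\in[\tau,1]$, and let $v_j^\delta(x)$ be the average of $v_j$ over $B(x,\delta)$. By the Cauchy--Schwarz inequality, $(\cM v_j^\delta)^2\le C\delta^{-d}\rho_j$. Since $d\le3$, \eqref{eq:rho} gives
\[
\tau\sum_j\|(\cM v_j^\delta)\phi_j\|^2\le C\ell^2N^{-1/4}.
\]
Moreover, $\|v_j-v_j^\delta\|\le\delta\|\nabla v_j\|\le A\delta$, and $\|v_j-v_j^\delta\|_\infty\le C\ell$ by Lemma \ref{lem:sup}. Lemma \ref{lem:disp} with $\eta=\delta$ and $w_j=\cM(v_j-v_j^\delta)/(C\ell)$ then gives
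\[
\tau\sum_j\|\cM(v_j-v_j^\delta)\,\phi_j\|^2\le C\ell^3N^{-1/4}.
\]

\emph{Step 3: the static weight.} We have $\langle x\rangle^{-2d}\le C\int1_{B(y,2)}(x)\langle y\rangle^{-2d}\,\rmd y$. Lemma \ref{lem:phase} with $y_j=y$ for all $j$ gives $\tau\sum_j\|\langle x\rangle^{-d}\phi_j\|^2\le CN^{-1}$. Together with Step 2, this proves the proposition.
\end{proof}

By duality, for every $I\subset\{0,\dots,J\}$ and all $h_k\in L^2$,
\begin{equation}\label{eq:dual}
\Big\|\tau\sum_{k\in I}S_{-t_k}\Pi_N(W_kh_k)\Big\|\le\kappa\Big(\tau\sum_{k\in I}\|h_k\|^2\Big)^{1/2},\qquad\kappa:=C\ell^{3/2}N^{-1/8}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:reg}}
Let $N\in[1,\Lambda]$ be chosen later. Put $z_j:=\Pi_N\nabla^sv_j$ and $h_k:=W_k^{-1}\nabla^sF_k$. By \eqref{eq:duhamel},
\begin{equation}\label{eq:z}
z_j=S_{t_j}z_0-i\tau\sum_{k<j}S_{t_j-t_k}\Pi_N(W_kh_k).
\end{equation}
Define the finite quantities
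\[
Y:=\Big(\tau\sum_j\|z_j\|_*^2\Big)^{1/2},\qquad H:=\Big(\tau\sum_k\|h_k\|^2\Big)^{1/2},\qquad T:=1+J\tau .
\]
By Lemma \ref{lem:moser}, \eqref{eq:Wbound} and the properties of $\|\cdot\|_*$,
\[
\|h_k\|\le C\ell^p\|W_kZ_k\|\le C\ell^{p+1}\big(\|v_k\|+\|\nabla^sv_k\|_*\big)\le C\ell^{p+1}\big(N^s+\|z_k\|_*\big).
\]
Therefore
\begin{equation}\label{eq:H}
H\le C\ell^{p+1}\big(N^sT^{1/2}+Y\big).
\end{equation}

We now estimate $Y$ from \eqref{eq:z}. By Lemma \ref{lem:disp}, the free term contributes at most $C\ell^{1/2}$. To treat the sum, divide the indices into the blocks $[nL,(n+1)L)$, $n\ge0$.

First consider the pairs $k<j$ that lie in one block $I$. By \eqref{eq:Wbound}, their contribution to $\|z_j\|_*$ is at most
\[
C\ell\tau\sum_{k\in I}\|h_k\|\le C\ell(L\tau)^{1/2}\Big(\tau\sum_{k\in I}\|h_k\|^2\Big)^{1/2}.
\]
Their contribution to $Y$ is thus at most $C\ell L\tau H\le C\ell N^{-1}H$.

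Next consider the pairs $k<j$ in different blocks. For integers $i,n\ge0$, let $I_{i,n}$ and $I'_{i,n}$ be the sets of indices in
\[
[2n\,2^iL,\,(2n+1)2^iL)\qquad\text{and}\qquad[(2n+1)2^iL,\,(2n+2)2^iL),
\]
respectively. Each such pair satisfies $k\in I_{i,n}$ and $j\in I'_{i,n}$ for exactly one $(i,n)$. Only $C\ell$ values of $i$ occur. For fixed $i$, the sets $I_{i,n}$ are disjoint, and so are the sets $I'_{i,n}$. Lemma \ref{lem:disp} and \eqref{eq:dual} give
\[
\sum_n\tau\sum_{j\in I'_{i,n}}\Big\|S_{t_j}\,\tau\sum_{k\in I_{i,n}}S_{-t_k}\Pi_N(W_kh_k)\Big\|_*^2
\le C\ell\kappa^2\sum_n\tau\sum_{k\in I_{i,n}}\|h_k\|^2\le C\ell\kappa^2H^2 .
\]
Taking square roots and summing over $i$, these pairs contribute at most $C\ell^{3/2}\kappa H\le C\ell^3N^{-1/8}H$ to $Y$.

Combining the three contributions with \eqref{eq:H}, we obtain
\[
Y\le C\ell^{1/2}+C\ell^{p+4}N^{-1/8}\big(N^sT^{1/2}+Y\big).
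\]
Choose $N:=\ell^{8(p+5)}$. For $\Lambda_0$ large we have $N\le\Lambda$ and $C\ell^{p+4}N^{-1/8}=C/\ell\le1/2$. Hence $Y\le CN^sT^{1/2}$. Finally, \eqref{eq:z}, \eqref{eq:dual} with $I=\{k<j\}$, and \eqref{eq:H} give
\[
\|z_j\|\le\|z_0\|+\kappa H\le CN^sT^{1/2}.
\]
Since $\|v_j\|_{H^s}\le C(N^s+\|z_j\|)$, the theorem follows with $\gamma=8(p+5)s$. \qed

\begin{proof}[Proof of Corollary \ref{cor:exact}]
The nonlinearity is energy-subcritical. By \eqref{eq:coercive} and the standard theory \cite{Caz}, the solution is global, bounded in $H^1$, and continuous in $H^s$. Let $A:=1+\|u_0\|_{H^s}+\sup_t\|u(t)\|_{H^1}$. Take $\Lambda_0$ from Theorem \ref{thm:reg} for the Lie--Trotter method and $M=1$. Fix $T\ge1$, and put
\[
\Lambda:=\Lambda_0+1+T+\sup_{0\le t\le T}\|u(t)\|_{H^2}.
\]
The Lie--Trotter method has local error $O(\tau^2)$ in $H^2$ on bounded sets of $H^4$, and Lipschitz constant $1+O(\tau)$ on bounded sets of $H^2$. By the usual argument \cite{Lub}, it converges to $u$ in $H^2$, uniformly on $[0,T]$, as $\tau=T/J\to0$. So \eqref{eq:apriori} holds for large $J$. Theorem \ref{thm:reg} and weak lower semicontinuity give
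\[
\sup_{0\le t\le T}\|u(t)\|_{H^s}\le C(\ln\Lambda)^\gamma(1+T)^{1/2}.
\]
In particular $\Lambda\le C(1+T)+C(\ln\Lambda)^\gamma\Lambda^{1/2}$, which forces $\Lambda\le C(1+T)$. This proves the first claim. The second follows by interpolating between $L^2$ and $H^s$ with $s$ large.
\end{proof}

\section{Energy estimates of the splitting methods}\label{sec:energy}

\subsection{The modified energy}
The next lemma is the classical formal construction \cite[Chapter IX]{HLW}. It needs no CFL condition because it is allowed to lose derivatives.

\begin{lemma}\label{lem:modified}
Assume \eqref{eq:A1}, and let $Q>r$ be an integer. There exist an integer $m$ and functionals $E_r,\dots,E_{Q-1}$ such that $\widetilde E:=E+\sum_{k=r}^{Q-1}\tau^kE_k$ satisfies
\[
|\widetilde E(u)-E(u)|\le C\tau^r(1+\|u\|_{H^m})^m,\qquad
|\widetilde E(\Phi_\tau u)-\widetilde E(u)|\le C\tau^Q(1+\|u\|_{H^m})^m
\]
for all $u\in H^m$ and $0<\tau\le1$.
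\end{lemma}

\begin{proof}
We argue for $u\in\bigcap_sH^s$; the general case follows by density. Let $\mathcal P$ be the space of real-valued finite sums of terms
\[
\int_{\R^d}c(x,u)\prod_{i=1}^\nu\partial^{\alpha_i}u_i\,\rmd x,\qquad\nu\ge2,\quad u_i\in\{u,\bar u\}.
\]
Here $c$ is smooth on $\R^d\times\C$, and each derivative of $c$ is bounded by a polynomial in $|u|$, uniformly in $x$. Each $\mathcal A\in\mathcal P$ satisfies $|\mathcal A(u)|\le C(1+\|u\|_{H^m})^m$ for some $m$, as one sees by putting two factors in $L^2$ and the others in $L^\infty$.

Each term of the variational derivative $\delta\mathcal A/\delta\bar u$ contains at least one factor $\partial^\alpha u_i$. Hence $\mathcal P$ is closed under the Poisson bracket
\[
D_{\mathcal B}\mathcal A:=\{\mathcal A,\mathcal B\}:=\rmd\mathcal A\,[-i\,\delta\mathcal B/\delta\bar u].
\]
This bracket is antisymmetric and satisfies the Jacobi identity. The functionals $\mathcal T:=\int|\nabla u|^2$ and $\mathcal U:=E-\mathcal T$ belong to $\mathcal P$, and
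\[
\partial_t\mathcal A(S_tu)=(D_{\mathcal T}\mathcal A)(S_tu),\qquad\partial_t\mathcal A(K_tu)=(D_{\mathcal U}\mathcal A)(K_tu).
\]
For bounded $t$ and $m\ge2$, we have $\|S_tu\|_{H^m}=\|u\|_{H^m}$, and $\|K_tu\|_{H^m}$ is bounded by a polynomial in $\|u\|_{H^m}$.

Apply Taylor's formula to each factor of $\Phi_\tau$ in turn. It shows that $\mathcal A(\Phi_\tau u)$ equals the sum of the terms of degree less than $Q$ in the formal series
\[
\mathcal L\mathcal A,\qquad\mathcal L:=e^{\tau b_0D_{\mathcal U}}e^{\tau a_0D_{\mathcal T}}\cdots e^{\tau b_{q-1}D_{\mathcal U}}e^{\tau a_{q-1}D_{\mathcal T}},
\]
up to a remainder bounded by $C\tau^Q(1+\|u\|_{H^m})^m$ for some $m$.

By the Baker--Campbell--Hausdorff formula, the coefficients of $\log\mathcal L$ are linear combinations of iterated commutators of $D_{\mathcal T}$ and $D_{\mathcal U}$. The Jacobi identity and \eqref{eq:order} then give
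\[
\mathcal L=\exp(\tau D_{\mathcal E}),\qquad\mathcal E=E+\sum_{k\ge r}\tau^kE_k,\quad E_k\in\mathcal P,
\]
as formal series. Since $\{\mathcal E,\mathcal E\}=0$, we have $\mathcal L\mathcal E=\mathcal E$. So $\mathcal L\widetilde E-\widetilde E$ has no term of degree less than $Q$, and both bounds follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Apply Lemma \ref{lem:modified} with $Q:=\lceil M\rceil+r+1$. For bounded $t$, the quantities $\|K_tw\|_{H^3}$ and $|t|^{-1}\|K_tw-w\|_{H^1}$ are bounded by a polynomial in $\|w\|_{H^3}$, and the same holds for $S_t$. After increasing $m$, we may therefore assume that $m\ge\max\{k,3\}$ and
\begin{equation}\label{eq:stagebound}
\|v_j\|_{H^3}+\tau^{-1}\|v_j-u^n\|_{H^1}\le C(1+\|u^n\|_{H^m})^m,\qquad nq\le j\le(n+1)q .
\end{equation}
Put $\theta:=\vep/(2m)$, and fix an integer $s>Mm/\theta$. We prove by induction that
\begin{equation}\label{eq:induction}
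\|u^n\|_{H^m}\le\tau^{-\theta},\qquad0\le n\tau\le\tau^{-M},
\end{equation}
if $\tau$ is small enough. All smallness conditions below are independent of $n$. The case $n=0$ is clear.

Suppose that \eqref{eq:induction} holds up to the index $n$. Then $(1+\|u^i\|_{H^m})^m\le C\tau^{-\vep/2}$ for $i\le n$. Summing the second bound of Lemma \ref{lem:modified} over at most $\tau^{-M-1}$ steps, and using the first bound at both ends, we get
\begin{equation}\label{eq:drift}
|E(u^i)-E(u_0)|\le C\tau^{r-\vep/2}+C\tau^{Q-M-1-\vep/2}\le\tau^{r-\vep},\qquad i\le n .
\end{equation}
By conservation of mass and \eqref{eq:coercive}, there is $A\ge A_0+1$, depending only on $A_0$, such that $\|u^i\|_{H^1}\le A-1$ for $i\le n$. Then \eqref{eq:stagebound} gives
\[
\|v_j\|_{H^1}\le A,\qquad\|v_j\|_{H^2}\le C\tau^{-\vep/2}\le\tau^{-1/4},\qquad0\le j\le J:=(n+1)q .
\]
Take $\Lambda:=\tau^{-1/4}$, so that $J\tau\le\Lambda^{4M+1}$. Theorem \ref{thm:reg}, with $4M+1$ in place of $M$, yields
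\[
\|u^{n+1}\|_{H^s}\le C|\ln\tau|^\gamma\tau^{-M/2}\le\tau^{-M}.
\]
By interpolation and the choice of $s$,
\[
\|u^{n+1}\|_{H^m}\le C\|u_0\|^{1-m/s}\tau^{-Mm/s}\le\tau^{-\theta}.
\]
This proves \eqref{eq:induction}. The theorem follows from \eqref{eq:induction}, \eqref{eq:drift} and \eqref{eq:coercive}. \qed

\begin{proof}[Proof of Corollary \ref{cor:soliton}]
By variational stability, there is $\delta'>0$ such that $\operatorname{dist}_{H^1}(w,\mathcal G_\mu)\le\eta$ whenever $|\|w\|^2-\mu|\le2\delta'$ and $|E(w)-E_\mu|\le2\delta'$. The set $\mathcal G_\mu$ is bounded in $H^1$ by \eqref{eq:coercive}. Mass and energy are uniformly continuous on bounded subsets of $H^1$. So, for small $\delta$, the mass and energy of $u_0$ are within $\delta'$ of $\mu$ and $E_\mu$. The scheme conserves the mass. By Theorem \ref{thm:main} with $\vep=1/4$, it changes the energy by at most $\delta'$ for $n\tau\le\tau^{-M}$, provided that $\tau$ is small.
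\end{proof}

\section{Comparison with the periodic problem}\label{sec:torus}

On $\T^d=(\R/2\pi\Z)^d$ the frequencies are discrete, and Lemma \ref{lem:phase} has no counterpart. The linear instability found by Weideman and Herbst \cite{WH} then destroys energy conservation, however smooth the data are. We include the short nonlinear argument.

\begin{proposition}\label{prop:torus}
Consider the Lie--Trotter method on $\T^d$ with $V=0$ and $f(\rho)=\rho$, and let $s\ge2$. There are step sizes $\tau\to0$ and corresponding initial data, bounded in $H^s(\T^d)$, such that $E(u^n)\ge c\tau^{-1}$ for some $n$ with $n\tau\le C|\ln\tau|$. Here $c,C>0$ do not depend on $\tau$.
\end{proposition}

\begin{proof}
For a large integer $k$, choose $\tau>0$ with $\vartheta:=\tau k^2=2\pi-\arctan\tau$. Then $\tau\sim2\pi k^{-2}$. We look for $u^n=e^{-in\tau}(1+w^n(kx_1))$, where $w^n=w^n(y)$ is defined on $\T$. The scheme becomes
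\[
w^{n+1}=\mathcal Sw^n+\mathcal R(w^n),\qquad\mathcal Sw:=e^{i\vartheta\partial_y^2}(w-2i\tau\operatorname{Re}w),
\]
where $\|\mathcal R(w)\|_{H^1}\le C\tau\|w\|_{H^1}^2$ for $\|w\|_{H^1}\le1$.

The shear $w\mapsto w-2i\tau\operatorname{Re}w$ of $\C\simeq\R^2$ has norm $\lambda:=\tau+\sqrt{1+\tau^2}$, so $\|\mathcal S\|_{H^1\to H^1}\le\lambda$. On the real plane $\C\cos y$, the map $\mathcal S$ is this shear followed by the rotation through $\arctan\tau$. It has determinant $1$ and trace $2\sqrt{1+\tau^2}$. Hence it has an eigenvector $e=\zeta\cos y$, $|\zeta|=1$, with eigenvalue $\lambda$.

Take $w^0=k^{-s}e$, so that $u^0$ is bounded in $H^s$, and put $\delta_n:=k^{-s}\lambda^n$. Let $c_0>0$ be a small constant. As long as $\delta_n\le c_0$, induction and $\lambda-1\ge\tau$ give
\[
\|w^n-\delta_ne\|_{H^1}\le C\tau\sum_{i<n}\lambda^{n-1-i}\delta_i^2\le C\delta_n^2 .
\]
The last $n$ with $\delta_n\le c_0$ satisfies $n\tau\le C\ln k$ and $\|\partial_yw^n\|_{L^2(\T)}\ge c$. Therefore $E(u^n)\ge ck^2\ge c\tau^{-1}$.
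\end{proof}

\section{Conclusion}\label{sec:concl}

For the nonlinear Schr\"odinger equation on $\R^2$ and $\R^3$, we proved that splitting methods nearly conserve the energy of large smooth solutions over times $\tau^{-M}$, for every $M$. No CFL condition and no non-resonance condition is needed, and ground states remain orbitally stable on this time scale. The reason is that a numerically resonant wave is too fast to keep interacting with the solution, whereas on the torus it interacts indefinitely. We have not treated the one-dimensional case, exponentially long times for analytic data, or the discretization in space.

\appendix
\section{Technical estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:moser}]
We drop the index $j$. We first recall a local form of the pointwise interpolation inequality of Maz'ya and Shaposhnikova \cite{MS}:
\begin{equation}\label{eq:interp}
|\nabla^kv|\le C(\cM v)^{1-k/s}Z^{k/s}\quad\text{almost everywhere},\qquad0\le k\le s .
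\end{equation}
For $k=s$ this follows from Lebesgue's differentiation theorem. For $k<s$ and $0<\delta\le1$, Sobolev's integral representation on $B(x,\delta)$ gives
\[
|\nabla^kv(x)|\le C\delta^{-k-d}\int_{B(x,\delta)}|v|+C\int_{B(x,\delta)}\frac{|\nabla^sv(y)|}{|x-y|^{d-s+k}}\,\rmd y
\le C\big(\delta^{-k}\cM v(x)+\delta^{s-k}Z(x)\big),
\]
where the last integral was split into dyadic shells. If $\cM v(x)=0$, then $v$ vanishes near $x$. Otherwise choose $\delta=(\cM v(x)/Z(x))^{1/s}\le1$, which gives \eqref{eq:interp}.

Since $f(0)=0$, we can write $f(|v|^2)=v\bar v\int_0^1f'(\theta|v|^2)\,\rmd\theta$. So \eqref{eq:F} takes the form
\[
F=c_1(x,v)\,Vv+c_2(x,v)\,v^2\bar v .
\]
Every derivative of $c_1$ and $c_2$ is bounded by a polynomial in $|v|$, uniformly in $x$ and $\tau\le1$. By the chain rule, each derivative of $F$ of order $s$ is a finite sum of terms
\[
c(x,v)\prod_{i=1}^\nu\partial^{\alpha_i}w_i,\qquad w_i\in\{v,\bar v\},\quad\sum_i|\alpha_i|\le s,\quad1\le\nu\le s+3 .
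\]
Here $|c|$ is bounded by a polynomial in $|v|$, and either $\nu\ge3$ or $c$ contains a factor $\partial^\beta V=O(\langle x\rangle^{-2d})$. By \eqref{eq:interp} and $\cM v\le Z$, the product is at most $C(\cM v)^{\nu-1}Z$ in modulus. Lemma \ref{lem:sup} gives $|v|+\cM v\le C\ell$. Each term is therefore bounded by
\[
C\ell^p\big((\cM v)^2+\langle x\rangle^{-2d}\big)Z\le C\ell^pW^2Z .\qedhere
\]
\end{proof}

\end{document}
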